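\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\BB}{\dot B^{d/2}_{2,\infty}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\begin{document}

\title[Schr\"odinger maps in the endpoint Besov space]
{Global existence and blow-up of Schr\"odinger maps in the endpoint Besov space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq2$ and every compact K\"ahler target, we prove that smooth data which are small in $\BB$ generate global smooth Schr\"odinger maps. The threshold does not depend on the $\dot H^{d/2}$ norm. Smallness cannot be dropped: we construct smooth solutions which blow up in finite time while staying bounded in $\BB$. The target is the round sphere in all sufficiently large dimensions, and a sphere of revolution in every dimension $d\geq3$.
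\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the initial-value problem for Schr\"odinger maps
\begin{equation}\label{SM}
\begin{cases}
&\partial_tu=J(u)\Delta u\,\text{ on }\,\R^d\times\R;\\
&u(0)=u_0,
\end{cases}
\end{equation}
where $d\geq2$ and $u$ takes values in a compact K\"ahler manifold $N$, isometrically embedded in $\R^n$. The matrix $J(p)$ is the complex structure of $T_pN$, extended by zero on the normal space. For the round sphere $\mathbb S^2\hookrightarrow\R^3$ the equation reads $\partial_tu=u\times\Delta u$.

For $Q\in N$ let $H^\infty_Q$ be the space of maps $f:\R^d\to N$ such that $f-Q\in H^k$ for all $k$. With $P_\lambda$ the Littlewood--Paley projections, let
\[
\|f\|_{\dot B^\sigma_{p,r}}=\big\|\lambda^\sigma\|P_\lambda f\|_{L^p}\big\|_{\ell^r_\lambda}.
\]
Thus $\dot H^{d/2}=\dot B^{d/2}_{2,2}\subset\BB$. We fix $\sigma_0=d+10$.

\begin{theorem}\label{Main1}
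Assume $d\geq2$ and $Q\in N$. There is $\varepsilon_0=\varepsilon_0(d,N)>0$ with the following property. If $u_0\in H^\infty_Q$ and
\[
\|u_0-Q\|_{\BB}\leq\varepsilon_0,
\]
then \eqref{SM} has a unique solution $u\in C(\R:H^\infty_Q)$. For $\sigma\in[d/2,\sigma_0]$ and $r\in[1,\infty]$,
\begin{equation}\label{unif}
\sup_{t\in\R}\|u(t)-Q\|_{\dot B^\sigma_{2,r}}\leq C\|u_0-Q\|_{\dot B^\sigma_{2,r}},
\end{equation}
and for all $T<\infty$ and integers $k\geq1$,
\begin{equation}\label{high}
\sup_{|t|\leq T}\|u(t)-Q\|_{H^k}\leq C(k,T,\|u_0-Q\|_{H^k}).
\end{equation}
\end{theorem}

Our second theorem shows that the smallness hypothesis cannot be replaced even by an a priori bound in the same norm.

\begin{theorem}\label{Main2}
There is $d_0$ such that the following holds in each of the cases

(a) $d\geq d_0$ and $N$ is the round sphere $\mathbb S^2$;

(b) $d\geq3$ and $N$ is $\mathbb S^2$ with a suitable smooth rotationally symmetric metric, depending on $d$.

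There are $Q\in N$, $T\in(0,\infty)$, and a solution $u\in C([0,T):H^\infty_Q)$ of \eqref{SM} such that
\[
\|\nabla u(t)\|_{L^\infty}\approx(T-t)^{-1/2}\ \text{ as }t\to T,\qquad\sup_{t<T}\|u(t)-Q\|_{\BB}<\infty.
\]
\end{theorem}

{\bf Remarks:} (1) Take a smooth nonconstant map $\mathbb S^{d-1}\to N$ close to $Q$, extend it homogeneously of degree $0$, and cut it off to $Q$ for $|x|\leq1/R$ and $|x|\geq R$. Theorem \ref{Main1} applies uniformly in $R$, although the $\dot H^{d/2}$ norm grows like $(\log R)^{1/2}$.

(2) The space $\BB$ is the endpoint of the critical Besov scale. It contains $\dot B^{d/p}_{p,r}$ for all $p\leq2$. For $p>2$ there is no bound like \eqref{unif} in $\dot B^{d/p}_{p,r}$, since letting the amplitude of the data tend to zero would give the same bound for $e^{it\Delta}$.

(3) One may replace $\sigma_0$ by any larger integer, at the cost of decreasing $\varepsilon_0$. We do not study the flow for rough data. We do not compute $d_0$, and blow-up for the round sphere when $3\leq d<d_0$ is left open.

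\medskip

For $N=\mathbb S^2$, global existence for data small in $\dot B^{d/2}_{2,1}$, $d\geq3$, is due to Ionescu--Kenig \cite{IoKe} and Bejenaru \cite{Be}. Bejenaru--Ionescu--Kenig \cite{BIK} treated data small in $\dot H^{d/2}$ for $d\geq4$, and Bejenaru--Ionescu--Kenig--Tataru \cite{BIKT} reached all $d\geq2$. Li \cite{Li1}, \cite{Li2} extended the latter theorem to compact K\"ahler targets; see also \cite{DoMa}.

Smallness in $\BB$ was considered for the sphere by Smith \cite{Sm} when $d=2$, under a subthreshold energy condition and an a priori $L^4$ bound (see also \cite{DoSm}), and by Dodson \cite{Do} when $d\geq3$. Dodson's theorem is the closest to Theorem \ref{Main1}. Its threshold depends on $\|u_0-Q\|_{\dot H^{d/2}}$. Theorem \ref{Main1} removes this dependence, includes $d=2$, and allows general targets.

Blow-up in dimension $2$ was proved by Merle--Rapha\"el--Rodnianski \cite{MRR} and Perelman \cite{Pe}. We know of no earlier example of blow-up from $H^\infty_Q$ data when $d\geq3$. Self-similar Schr\"odinger maps are known \cite{GSZ}, but in general their profiles have an oscillating tail, and then the solution has no regular limit away from the singular point. The difficulty is to find a profile without such a tail. For the analogous problem for semilinear Schr\"odinger equations see \cite{DoSc}, and see \cite{Op} for self-similar blow-up of a defocusing equation in dimension $12$. Adapting the target to produce blow-up is familiar from wave maps \cite{CST}.

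We choose no gauge in the proof of Theorem \ref{Main1}. The gauge potentials of \cite{BIK} and \cite{BIKT} are controlled by square sums over frequencies, and such sums are not available here. Instead we represent the part of $u$ at frequency $\lambda$ by a vector field along a regularization of $u$. This field solves a covariant Schr\"odinger equation. Interaction Morawetz identities involve only the curvature of the connection, and the contribution of the curvature converges geometrically.

These identities originate in \cite{CKSTT}; we use the bilinear form of Planchon--Vega \cite{PV}, which was applied to Schr\"odinger maps in \cite{Sm}, \cite{DoSm}, \cite{Do}. Frequency envelopes are due to Tao \cite{Ta}. In dimension $2$ the identities give no $L^4$ estimate, and we exploit instead the vanishing of certain symbols on the diagonal. This device, and the bootstrap on bilinear bounds, are taken from Ifrim--Tataru \cite{IT1}, \cite{IT2}. Here the vanishing comes from the symmetries of the K\"ahler curvature tensor.

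Section \ref{s2} contains the derivation of the covariant equation, and section \ref{s3} its perturbative analysis. The main nonlinear estimate is deferred to section \ref{s5}. Theorem \ref{Main1} is proved in section \ref{s4} and Theorem \ref{Main2} in section \ref{s6}. In sections \ref{s2}--\ref{s5} constants depend only on $d$ and $N$, unless we say otherwise. Repeated spatial indices are summed, and $f^y(x)=f(x+y)$.

\section{The frequency-localized Schr\"odinger map}\label{s2}

\subsection{A geometric construction}

Let $\pi(p)$ be the orthogonal projection onto $T_pN$ and $\PP(p)=(\pi(p)-iJ(p))/2$. Then $\PP(p)$ is the orthogonal projection of $\C^n$ onto $T^{1,0}_pN$, $\PP J=i\PP$, and the Levi-Civita connection on $T^{1,0}N$ is $\PP\partial$. Let $\Pi$ be the nearest-point projection onto $N$. We extend smooth functions on $N$ or $N\times N$ to the ambient space by composing with $\Pi$ and cutting off.

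Around any $p_0\in N$ there are holomorphic coordinates (Bochner \cite{Bo}) in which the Christoffel symbols satisfy
\begin{equation}\label{boch}
\Gamma_z(a,c)=S_{p_0}(a,z,c)+O(|z|^2).
\end{equation}
Here $S$ is a constant multiple of the curvature tensor. It is linear and symmetric in the first and third arguments and antilinear in the second. We let $S_p$ act on $\C^n$ by first applying $\PP(p)$ to each argument. The form $\mathsf S_p(a_1,a_2,a_3,a_4)=\langle S_p(a_1,a_2,a_3),a_4\rangle$ satisfies
\begin{equation}\label{sym}
\overline{\mathsf S_p(a_1,a_2,a_3,a_4)}=\mathsf S_p(a_2,a_1,a_4,a_3).
\end{equation}

\begin{lemma}\label{Phi}
There is a smooth function $\Phi(p,q)\in T^{1,0}_pN$ on $N\times N$, holomorphic in $q$ near the diagonal, such that for $z=q-p$, $X\in T_pN$, $Y\in T_qN$,
\begin{align}
\Phi&=\PP(p)z+O(|z|^2),\label{Phi0}\\
\nabla_{(X,0)}\Phi&=-\PP(p)X+\tfrac12S_p(z,X,z)+O(|z|^3|X|),\label{Phi1}\\
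\nabla^2_{(X,Y),(X,Y)}\Phi&=-S_p(Y,z,Y)+S_p(2Y-X,X,z)+O(|z|^2(|X|+|Y|)^2).\label{Phi2}
\end{align}
\end{lemma}

\begin{proof}
We ask that, at $q=p$, the holomorphic function $\Phi(p,\cdot)$ vanish and have differential $\PP(p)$, and that its second and third covariant derivatives vanish on $(w,w)$ and $(w,w,w)$ for all $w\in T_p^{1,0}N$. In any holomorphic chart, with $w=q-p$, this is equivalent to
\[
\Phi=w+\tfrac12\Gamma_p(w,w)+\tfrac16\big[(\partial_w\Gamma_p)(w,w)+\Gamma_p(w,\Gamma_p(w,w))\big]+O(|w|^4),
\]
where $\partial_w$ is the holomorphic derivative. So $\Phi$ exists locally. The conditions are affine, so a partition of unity in $p$ and a cutoff away from the diagonal give a global $\Phi$.

In the coordinates \eqref{boch} we obtain
\[
\Phi=w+\tfrac12S(w,p,w)+O((|p|+|q|)^4).
\]
This gives \eqref{Phi0} and \eqref{Phi1} at $p=0$. Now let $p$ and $q$ move along geodesics with velocities $X$ and $Y$. At $p=0$ we have $p''=0$ and $q''=-S(Y,q,Y)+O(|q|^2|Y|^2)$. The second covariant derivative is $\Phi''+S(X,X,\Phi)$, and up to an admissible error $\Phi''=q''+2S(Y-X,X,q)$. This is \eqref{Phi2}.
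\end{proof}

\subsection{A composition estimate}

Frequencies $\lambda,\mu,\nu$ range over $(6/5)^{\mathbb Z}$. Let $\eta$ be smooth, real and radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq6/5$. Let $\varphi(\xi)=\eta(\xi)-\eta(6\xi/5)$, which is supported in $5/6\leq|\xi|\leq6/5$. Let $K=\mathcal F^{-1}\varphi$, $P_\lambda=\varphi(D/\lambda)$, and $u_\lambda=P_\lambda u$. Let $\widetilde P_\lambda$ be a similar multiplier, supported in $4/5\leq|\xi|/\lambda\leq5/4$, with $\widetilde P_\lambda P_\lambda=P_\lambda$. We fix a frequency $\kappa\leq1/100$.

Assume that $u\in C(I:H^\infty_Q)$ solves \eqref{SM} on a compact interval $I$, with $\|u(t)-Q\|_{\BB}\leq\epsilon\ll1$. By Bernstein's inequality $|u_\mu|\lesssim\epsilon$. Let $b_\lambda=Q+\sum_{\mu\leq\kappa\lambda}u_\mu$. Averaging $|b_\lambda(x)-u(x')|$ over $|x'-x|\leq1/\lambda$ shows that $b_\lambda$ is within $C\epsilon$ of $N$. We define
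\begin{gather*}
p_\lambda=\Pi(b_\lambda),\qquad\zeta_\lambda=\widetilde P_\lambda[\PP(b_\lambda)u_\lambda],\\
v_\lambda(x,t)=\int K(y)\,\Phi\big(p_\lambda(x,t),u(x+y/\lambda,t)\big)\,dy.
\end{gather*}
The function $v_\lambda$ takes values in $T^{1,0}_{p_\lambda}N$. These definitions respect the scaling $u(x,t)\mapsto u(\lambda x,\lambda^2t)$. So we usually take $\lambda=1$ and write $b,p,v$ for $b_1,p_1,v_1$.

A {\it weight} is a nonnegative function of the frequency. Given weights $w_1,\ldots,w_r$, we write $f\prec w_1\cdots w_r$ if
\[
|f(x,t)|\leq C\sum_{\mu_1,\ldots,\mu_r}\prod_{i=1}^rw_i(\mu_i)\int\prod_{i=1}^r|u_{\mu_i}(x+y_i,t)|\,dm_{\mu_1,\ldots,\mu_r}(y)
\]
for some probability measures $m_{\mu_1,\ldots,\mu_r}$ independent of $x$ and $t$. The product is formal: each factor has its own frequency. We write $f\prec M+M'$ for a sum of two such functions, and $f\prec_1M$ if both $f\prec M$ and $\nabla f\prec M$. These relations are compatible with products, translations, and convolutions with finite measures. With $n_0=3\sigma_0$, we use the weights
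\[
g=\min(\mu,1),\quad G=\mu,\quad h=\min(\mu^{n_0},1),\quad H=\min(\mu^{n_0},\mu),
\]
and the indicator $\mathbf 1_\nu$ of a single frequency $\nu$. Notice that $h\leq g\leq G$. The identity
\[
u^y-b=\sum_{\mu>\kappa}u_\mu^y+\sum_{\mu\leq\kappa}\int_0^1y\cdot\nabla u_\mu^{\theta y}\,d\theta
\]
and its analogue for $b^y-b$ give
\begin{equation}\label{basic}
u^y-b,\ b^y-b\prec\langle y\rangle g;\qquad\nabla u,\nabla b\prec G;\qquad u-b\prec h;\qquad\nabla(u-b)\prec H.
\end{equation}
Since $|b-p|\leq|b-u|$, we also have $b-p,\nabla b,\nabla^2b\prec_1g$.

\begin{lemma}\label{comp}
Assume that $F$ is a smooth matrix-valued function on $N\times N$ and $F(p,q)=O(|p-q|^r)$. Assume $r\geq1$, $0\leq l\leq\min(r,2)$, $r+l\leq4$. If $K'$ is $K$ or one of its derivatives, then
\[
\int K'(y)F(p,u^y)(\nabla u^y)^{\otimes l}\,dy\prec_1g^{r-1}hG^l+l\,g^rG^{l-1}H.
\]
\end{lemma}

\begin{proof}
We first bound the integral itself, allowing also $(r,l)=(1,2)$. We have $F(p,u^y)=F(b,u^y)$, and the extension of $F$ vanishes to order $r$ on the diagonal. By \eqref{basic} and the mean value theorem, replacing $u^y$ by $b^y$ everywhere produces an acceptable error.

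In the remaining integral write $K'=\sum_{|\alpha|=2n_0+8}\partial^\alpha K_\alpha$, with $K_\alpha$ Schwartz, and integrate by parts. The resulting terms are bounded by
\[
\int|K_\alpha(y)|\,|b^y-b|^{\max(r-j,0)}\prod_{i=1}^{j+l}|\nabla^{k_i}b^y|\,dy,\qquad k_i\geq1,\quad\sum k_i=2n_0+8+l.
\]
Expand the factors of the product in frequencies $\mu_i\leq\kappa$. Keep the factor with the largest frequency $\mu_{\max}$ and $\min(j,r)+l-1\leq3$ others. Discard the rest, of which there are at most $2n_0+8$, using $|u_\mu|\lesssim1$. The gain $\prod\mu_i^{k_i}$ is at most $\mu_{\max}^{n_0}$, times $\mu_i$ for each other kept factor, times the summable quantity $\mu_i^{1/2}$ for each discarded factor. So these terms are $\prec g^{r+l-1}h$.

A derivative in $x$ either moves to $K'$, or falls on $b$. In the second case it produces a factor $\nabla b\prec g$ and lowers $r$ by one, which suffices if $r\geq2$. If $r=1$, we subtract from the differentiated $F$ its value at $(b,b)$. This value contributes $0$ if $l=0$, and a term $\prec gH$ if $l=1$. The difference is handled by the case $r=1$, since $\nabla b$ is bounded.
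\end{proof}

\begin{lemma}\label{compare}
If $m\in C_c^\infty(\R^d)$ is fixed and $\mu\gtrsim1$, then
\begin{equation}\label{replace}
\PP(p)\,(m(D/\mu)u_\mu)^y-(m(D/\mu)\zeta_\mu)^y\prec\langle y\rangle\,g\mathbf 1_\mu.
\end{equation}
Moreover,
\begin{equation}\label{vu}
v\prec_1h,\qquad v-\PP(p)u_1\prec_1gh,\qquad v-\zeta_1\prec gh,\qquad u_1-2\Re\zeta_1\prec gh.
\end{equation}
\end{lemma}

\begin{proof}
The left-hand side of \eqref{replace} is the integral of $[\PP(b)-\PP(b_\mu^{y+y'})]u_\mu^{y+y'}$ against the kernel of $m(D/\mu)\widetilde P_\mu$. As in \eqref{basic}, $b-b_\mu^{y+y'}\prec\langle y+y'\rangle g$. This proves \eqref{replace}.

The first two bounds in \eqref{vu} follow from \eqref{Phi0} and Lemma \ref{comp}, and the third then follows from \eqref{replace}. For the last, note that $u_1-2\Re\PP(p)u_1=\int K(y)(1-\pi(p))(u^y-p)\,dy$ and that $(1-\pi(p))(q-p)=O(|q-p|^2)$.
\end{proof}

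\subsection{Derivation of the covariant equation}

Let $D_\alpha=\PP(p)\partial_\alpha$, and let $\QQ=g^2GH+ghG^2$.

\begin{proposition}\label{eqn}
The function $f=(iD_t+D_jD_j)v$ satisfies $f-\TT\prec_1\QQ$, where, with $z=u^y-b$,
\begin{equation}\label{cubic}
\begin{split}
\TT=\int K(y)\big[&S_p(z,\Delta b,z)-S_p(\partial_ju^y,z,\partial_ju^y)\\
&+S_p(2\partial_ju^y-\partial_jb,\partial_jb,z)\big]\,dy.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
The function $b$ is the convolution of $u$ with a Schwartz kernel. In $\partial_tb$ write $J(u^y)=J(p)+(J(u^y)-J(p))$ and integrate by parts once in the second term. This gives $\partial_tb-J(p)\Delta b\prec_1G^2$. Since $d\Pi(b)-\pi(p)\prec_1g$, it follows that
\begin{equation}\label{dp}
\begin{gathered}
\partial_tp-J(p)\Delta b\prec_1G^2,\\
\pi(p)(\Delta p-\Delta b)\prec_1g^2,\qquad\partial_jp-\pi(p)\partial_jb\prec_1g^2.
\end{gathered}
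\end{equation}
The chain rule for the map $(p,u^y)$ into $N\times N$ gives
\[
f=\int K(y)\big[i\nabla_{(\partial_tp,0)}\Phi+\nabla_{(\pi(p)\Delta p,0)}\Phi+B(p,u^y)\Delta u^y+\nabla^2_{Z_j,Z_j}\Phi\big]\,dy,
\]
where $Z_j=(\partial_jp,\partial_ju^y)$ and $B(p,q)=i\,d_q\Phi\,J(q)+d_q\Phi\,\pi(q)$.

By holomorphy $B$ vanishes near the diagonal. After one integration by parts, its contribution is $\prec_1\QQ$ by Lemma \ref{comp} with $(r,l)=(3,1)$ and $(2,2)$.

In the first two terms, the part $-\PP(p)X$ of \eqref{Phi1} drops out because $\int K=0$. What remains has coefficients $O(|q-p|^2)$, whose integral is $\prec_1gh$. By \eqref{dp} we may therefore replace $\partial_tp$ by $J(p)\Delta b$ and $\Delta p$ by $\Delta b$. The remainder in \eqref{Phi1} then contributes $\prec_1g^3h$. By antilinearity the two main terms add up to the first term of \eqref{cubic}. Here we may replace $u^y-p$ by $z$, since $\PP(p)(b-p)=0$.

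In the last term we use \eqref{Phi2}. The remainder is handled by Lemma \ref{comp} with $r=2$ and $l=0,1,2$. In the main terms we replace $\partial_jp$ by $\partial_jb$, using \eqref{dp} and Lemma \ref{comp} with $r=1$.
\end{proof}

\section{Perturbative analysis of the covariant equation}\label{s3}

\subsection{The bootstrap bounds and their consequences}

An {\it envelope} is a positive sequence with
\[
c_\mu\leq\max\big((\mu/\lambda)^{1/20},(\lambda/\mu)^{\sigma_0}\big)\,c_\lambda\quad\text{for all }\lambda,\mu.
\]
Let $r_0=4+2/d$. We say that $u$ is {\it controlled} by $c$ on $I$ if, for all $\lambda$ and all $y\in\R^d$,
\begin{align}
\lambda^{d/2}\|u_\lambda\|_{L^\infty_tL^2_x}+\lambda^{(d+2)/r_0}\|u_\lambda\|_{L^{r_0}}&\leq c_\lambda,\label{H1}\\
\|u_\lambda\otimes u_\mu^y\|_{L^2}&\leq\mu^{-\frac12}\lambda^{-\frac{d+1}2}c_\lambda c_\mu&&\text{if }\mu\leq\lambda/10,\label{H2}\\
\|\zeta_\lambda\otimes\overline\zeta{}_\mu^y\|_{L^2_t\dot H^{1/2}_x}&\leq\lambda^{-\frac{d+1}2}c_\lambda c_\mu&&\text{if }10^{-3}\lambda\leq\mu\leq\lambda.\label{H3}
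\end{align}
Norms are taken over $\R^d\times I$. In this section and in section \ref{s5} we assume that $u$ is controlled by an envelope $c$ with $\sup c_\lambda\leq\epsilon\ll1$. Let $g_\lambda=g(\cdot/\lambda)$ and $h_\lambda=h(\cdot/\lambda)$.

\begin{lemma}\label{prod}
(a) If $E\prec gh$ then $\|E\|_{L^\infty_tL^2_x}+\|E\|_{L^{r_0}}\lesssim\epsilon c_1$.

(b) If $E\prec g^2h$ then $\|E\|_{L^2}\lesssim\epsilon^2c_1$.

(c) If $E\prec g_\lambda h_\lambda h_\mu$ then $\|E\|_{L^2}\lesssim\epsilon\min(\lambda,\mu)^{-1/2}\max(\lambda,\mu)^{-(d+1)/2}c_\lambda c_\mu$.

(d) If $E\prec\QQ h$ then $\|E\|_{L^1}\lesssim\epsilon^3c_1^2$.
\end{lemma}

\begin{proof}
We use the bounds
\begin{equation}\label{sums}
\sum g(\mu)\mu^{-\alpha}\lesssim1,\qquad\sum h(\mu)\mu^{-\alpha}c_\mu\lesssim c_1,\qquad\sum H(\mu)\mu^{-\alpha}c_\mu\lesssim c_1,
\end{equation}
valid for $\alpha$ in $(0,1)$, $(1/20,d+1]$, and $(21/20,d+1]$ respectively. By \eqref{H1}, $\|u_\mu\|_{L^r}\lesssim\mu^{-(d+2)/r}c_\mu$ for $r\in[r_0,\infty]$.

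For (a), put the lower frequency in $L^\infty$. With $\beta=d/2$ or $\beta=(d+2)/r_0\geq4/5$, the bound $\max(\mu,\nu)^{-\beta}\leq\mu^{-1/2}\nu^{1/2-\beta}$ and \eqref{sums} suffice.

Let $U_i$ be any translate of $|u_{\mu_i}|$, with $\mu_1\leq\mu_2\leq\ldots$. We claim that
\begin{equation}\label{tri}
\|U_1U_2U_3\|_{L^2}\lesssim\mu_1^{-2/5}\mu_2^{-1/10}\mu_3^{-(d+1)/2}c_{\mu_1}c_{\mu_2}c_{\mu_3}.
\end{equation}
If $\mu_2\leq\mu_3/10$, use \eqref{H2} and put $U_1$ in $L^\infty$. Otherwise use H\"older's inequality with exponents $(4d+2,r_0,r_0)$ and the fact that $(d+2)/(4d+2)\leq2/5$.

Because the frequencies are ordered, \eqref{tri} remains true with $\prod\mu_i^{-\alpha_i}$ whenever $\sum\alpha_i=(d+2)/2$, $\alpha_1\geq2/5$, and $\alpha_3\leq(d+1)/2$. For (b), assign the exponents $(1/2,1/2,d/2)$ to $(g,g,h)$. For (c) with $\mu\leq\lambda$, assign $(1/2,d/2,1/2)$ to $(g_\lambda,h_\lambda,h_\mu)$. For (c) with $\mu>\lambda$, assign $(d+1)/2$ to $h_\mu$, and $2/5$ and $1/10$ to the lower and the higher of the other two frequencies. In each case \eqref{sums} applies.

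Next, for any $\alpha_i\in[1/2,(d+1)/2]$ with $\sum\alpha_i=d+2$,
\[
\|U_1\cdots U_5\|_{L^1}\lesssim\prod\mu_i^{-\alpha_i}c_{\mu_i}.
\]
If $\mu_1>\mu_5/10$, put every factor in $L^5$, recalling that $r_0\leq5$. Otherwise apply \eqref{H2} to $U_1U_5$ and \eqref{tri} to $U_2U_3U_4$, and use the ordering.

Now $\QQ h=g(gH)(Gh)+g(Gh)(Gh)$. Assign $1/2$ to the single $g$, and $(1/2,d/2+1/4)$ to the pair $(g,H)$. To each pair $(G,h)$ assign $(3/4,d/2)$ if the frequency of $G$ is at most $1$, and $(5/4,(d-1)/2)$ otherwise. All the sums converge, and (d) follows.
\end{proof}

\subsection{Linear estimates}

In this subsection $p$ is any smooth map into $N$ with bounded derivatives, and $v\in C^1(I:H^\infty)$ takes values in $T_p^{1,0}N$. Let $f=(iD_t+D_lD_l)v$, $\rho=|v|^2$, $j_k=\Im\langle D_kv,v\rangle$, and $\sigma_{kl}=\Re\langle D_kv,D_lv\rangle$. Differentiating, we find
\begin{equation}\label{flux}
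\partial_t\rho=-2\partial_kj_k+e_0,\qquad\partial_tj_k=\tfrac12\partial_k\Delta\rho-2\partial_l\sigma_{kl}+e_k,
\end{equation}
where $e_0=2\Im\langle f,v\rangle$ and
\[
e_k=\Re\langle f,D_kv\rangle-\Re\langle D_kf,v\rangle+\Im\langle[D_t,D_k]v,v\rangle+2\Re\langle[D_l,D_k]v,D_lv\rangle.
\]
The commutators are curvature terms, so $|[D_\alpha,D_\beta]v|\lesssim|\partial_\alpha p||\partial_\beta p||v|$.

For $r>0$ let $a(x)=(r^2+|x|^2)^{1/2}$ and $a_{kl}=\partial_k\partial_la$. Let $\mathcal W$ consist of the constant $1$ and all translates of the functions $\partial_ka$, for all $r$. We define
\[
\|e\|_{\NN}=\int_I\sup_{W\in\mathcal W}\Big|\int We\,dx\Big|\,dt\leq\|e\|_{L^1}
\]
and
\begin{align*}
m_0(v)&=\|v\|^2_{L^\infty_tL^2_x}+\|e_0\|_{\NN}+\||\nabla p|v\|_{L^2}^2,\\
m_1(v)&=\|v\|_{L^\infty_tL^2_x}\|\nabla v\|_{L^\infty_tL^2_x}+\sum_{k=1}^d\|e_k\|_{\NN}.
\end{align*}
For two functions $v,v'$ let $F_k=(\partial_{x_k}+\partial_{y_k})(v(x)\otimes\overline{v'}(y))$ and
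\[
\II_r(v,v')=\int_I\iint a_{kl}(x-y)\Re\langle F_k,F_l\rangle\,dxdydt.
\]
Since $a$ is convex, $\II_r^{1/2}$ is a seminorm of $F$.

\begin{proposition}\label{mor}
(a) If $v,v'$ are as above, along possibly different maps $p,p'$, then uniformly in $r$
\[
\II_r(v,v')\lesssim m_0(v)m_1(v')+m_1(v)m_0(v').
\]

(b) For scalar functions $\chi\in C(I:H^\infty)$,
\[
\big\||\nabla|^{(3-d)/2}|\chi|^2\big\|_{L^2}^2\lesssim\sup_r\II_r(\chi,\chi).
\]
\end{proposition}

\begin{proof}
Unprimed quantities are evaluated at $x$ and primed ones at $y$. Let $M=\iint\partial_ka(x-y)(j_k\rho'-\rho j'_k)$. By \eqref{flux},
\begin{align*}
\frac{dM}{dt}={}&\iint a_{kl}\big(2\sigma_{kl}\rho'+2\rho\sigma'_{kl}+\partial_k\rho\,\partial_l\rho'-4j_kj'_l\big)\\
&+\iint\partial_ka\,\big(e_k\rho'+j_ke_0'-e_0j_k'-\rho e_k'\big).
\end{align*}
The first integrand equals $2a_{kl}\Re\langle F^D_k,F^D_l\rangle$, where $F_k^D=D_kv\otimes\overline{v'}+v\otimes\overline{D_kv'}$. Integrating in time proves (a) with $F^D$ in place of $F$. To pass to $F$ we use $|\partial v-Dv|\lesssim|\nabla p||v|$, the bound $|a_{kl}(x)|\lesssim|x|^{-1}$, and Hardy's inequality $\int|x-y|^{-1}|v'(y)|^2dy\lesssim\|v'\|_{L^2}\|\nabla v'\|_{L^2}$.

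For (b), let $\widetilde F_k=\partial_k\chi(x)\chi(y)-\chi(x)\partial_k\chi(y)$. Then
\[
a_{kl}\Re(F_k\overline{F_l})=a_{kl}\Re(\widetilde F_k\overline{\widetilde F_l})+a_{kl}\,\partial_k|\chi|^2(x)\,\partial_l|\chi|^2(y).
\]
The first term is nonnegative. In the second let $r\to0$, and use that the Fourier transform of $\partial_k\partial_l|x|$ is a positive multiple of $\xi_k\xi_l|\xi|^{-d-1}$.
\end{proof}

\subsection{Nonlinear estimates}

We return to $p=p_1$ and $v=v_1$.

\begin{lemma}\label{source}
We have
\[
\||\nabla p|v\|_{L^2}^2+\sum_{k=0}^d\|e_k\|_{\NN}\lesssim\epsilon^2c_1^2.
\]
\end{lemma}

The proof is given in section \ref{s5}.

\section{Proof of Theorem \ref{Main1}}\label{s4}

\subsection{A priori estimates}

\begin{proposition}\label{boot}
Assume that $u$ is controlled on $I=[-T,T]$ by an envelope $c$ with $\sup c_\lambda\leq\epsilon\ll1$. Assume also that $\lambda^{d/2}\|P_\lambda u_0\|_{L^2}\leq c_\lambda/A$ for all $\lambda$. Then $u$ is controlled on $I$ by $C\widetilde c$, where $\widetilde c=(A^{-1}+\epsilon^{1/2})c$.
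\end{proposition}

\begin{proof}
By \eqref{vu} and Lemma \ref{prod}(a), $\|v(0)\|_{L^2}\lesssim\widetilde c_1$. The first identity in \eqref{flux} and Lemma \ref{source} give $\|v\|_{L^\infty_tL^2_x}\lesssim\widetilde c_1$. By \eqref{vu} the same bound holds for $\zeta_1$, $u_1$, and $\nabla v$. After rescaling, this is the first half of \eqref{H1}, and
\[
m_0(v_\lambda)+\lambda^{-1}m_1(v_\lambda)\lesssim\lambda^{-d}\widetilde c_\lambda^{\,2}.
\]
Proposition \ref{mor}(a) then gives, for $\mu\leq\lambda$ and all $r$ and $y$,
\begin{equation}\label{Ibound}
\II_r(v_\lambda,v_\mu^y)\lesssim\lambda^{1-d}\mu^{-d}\,\widetilde c_\lambda^{\,2}\widetilde c_\mu^{\,2}.
\end{equation}
By \eqref{vu} and Lemma \ref{prod}(c), the functions
\begin{equation}\label{errors}
v_\lambda\otimes\overline v{}_\mu^y-\zeta_\lambda\otimes\overline\zeta{}_\mu^y\quad\text{and}\quad u_\lambda\otimes u_\mu^y-4\Re\zeta_\lambda\otimes\Re\zeta_\mu^y
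\end{equation}
have $L^2$ norm $\lesssim\mu^{-1/2}\lambda^{-(d+1)/2}\widetilde c_\lambda\widetilde c_\mu$.

Assume $\mu\leq\lambda/10$ and take $r=1/\mu$. Then $(a_{kl})\gtrsim\mu\,\mathrm{Id}$ on the ball of radius $1/\mu$. So \eqref{Ibound} gives, for every $y_0$,
\[
\mu^d\int_{|y-y_0|\leq1/\mu}\|\nabla(v_\lambda\otimes\overline v{}_\mu^y)\|_{L^2}^2\,dy\lesssim\mu^{-1}\lambda^{1-d}\,\widetilde c_\lambda^{\,2}\widetilde c_\mu^{\,2}.
\]
The Fourier transform of $\zeta_\lambda\otimes\overline\zeta{}_\mu^y$ is supported in $\lambda/2\leq|\xi|\leq2\lambda$. Projecting onto this annulus and using \eqref{errors}, we obtain \eqref{H2} with $C\widetilde c$, on average over every ball of radius $1/\mu$. The averaging is removed by the inequality $|u_\mu|\lesssim\mu^d\int\langle\mu y\rangle^{-d-1}|u_\mu^y|\,dy$.

Assume $10^{-3}\lambda\leq\mu\leq\lambda$. Let $\phi$ and $\psi$ be components of $v_\lambda$ and $v_\mu^y$. By \eqref{Ibound} and the triangle inequality, $\chi=\phi+i^j\psi$ satisfies $\II_r(\chi,\chi)\lesssim\lambda^{1-2d}\widetilde c_\lambda^{\,2}\widetilde c_\mu^{\,2}$. Proposition \ref{mor}(b) and polarization give
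\[
\||\nabla|^{(3-d)/2}(\phi\overline\psi)\|_{L^2}\lesssim\lambda^{1/2-d}\,\widetilde c_\lambda\widetilde c_\mu.
\]
We project onto $|\xi|\leq4\lambda$, where $|\xi|^{1/2}\lesssim\lambda^{(d-2)/2}|\xi|^{(3-d)/2}$, and use \eqref{errors}. This proves \eqref{H3} with $C\widetilde c$.

In particular $|\zeta_1|^2$ has norm $\lesssim\widetilde c_1^{\,2}$ in $L^2_tL_x^{2d/(d-1)}$, by Sobolev's inequality, and in $L^\infty_tL^1_x$. By interpolation the same is true in $L^{r_0/2}$. The second half of \eqref{H1} now follows from \eqref{vu} and Lemma \ref{prod}(a).
\end{proof}

We may assume that $u_0$ is not constant. Define the envelope
\[
c^0_\lambda=\sup_\mu\ \min\big((\mu/\lambda)^{\sigma_0},(\lambda/\mu)^{1/20}\big)\,\mu^{d/2}\|P_\mu u_0\|_{L^2}\leq\varepsilon_0.
\]
Let $u\in C([-T_0,T_0]:H^\infty_Q)$ be a solution. For $T\leq T_0$ let $A(T)$ be the least $A$ such that $u$ is controlled by $Ac^0$ on $[-T,T]$. Then $A(0)\leq1$.

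The function $A(T)$ is finite and continuous. Indeed, with constants depending on $u$, Bernstein's inequality shows that \eqref{H1}--\eqref{H3} hold on $[-T_0,T_0]$ with $c_\lambda$ replaced by $C\min(\lambda^{d/2},\lambda^{-\sigma_0-1})$. This is $o(c^0_\lambda)$ as $\lambda\to0$ and as $\lambda\to\infty$. So only finitely many frequencies matter, and for these the norms are continuous in $T$, uniformly in $y$.

If $A(T)\leq A_0$, Proposition \ref{boot} gives $A(T)\leq C(1+A_0^{3/2}\varepsilon_0^{1/2})$. This is at most $A_0/2$ if we fix $A_0$ large and then $\varepsilon_0$ small. Hence $A(T_0)\leq A_0$, and
\[
\lambda^{d/2}\|u_\lambda(t)\|_{L^2}\lesssim c^0_\lambda\quad\text{for }|t|\leq T_0.
\]
Young's inequality for sequences now gives \eqref{unif} on $[-T_0,T_0]$.

\subsection{Existence and uniqueness of solutions}

We use the following standard local theorem; see \cite{DW}, \cite{Mc}, \cite{KLPST}.

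\begin{proposition}\label{local}
For $u_0\in H^\infty_Q$ there is $T=T(\|u_0-Q\|_{H^{\sigma_0}})>0$ such that \eqref{SM} has a unique solution $u\in C([-T,T]:H^\infty_Q)$. For integers $k\geq\sigma_0$ and $|t|\leq T$, it satisfies $\|u(t)-Q\|_{H^k}\leq C(k,\|u_0-Q\|_{H^k})$.
\end{proposition}

The energy $\|\nabla u(t)\|_{L^2}^2$ is conserved, and integration by parts gives
\[
\big|\partial_t\|u-Q\|_{L^2}^2\big|\lesssim\|\nabla u\|_{L^2}^2.
\]
Together with \eqref{unif}, this proves \eqref{high} for $1\leq k\leq\sigma_0$ on the interval of existence. (If $k<d/2$, estimate the high frequencies by the $\BB$ norm.) Proposition \ref{local} can therefore be iterated with a uniform time step on any bounded interval. This gives the global solution and \eqref{high} for $k>\sigma_0$. Theorem \ref{Main1} is proved.

\section{Proof of Lemma \ref{source}}\label{s5}

The functions $\nabla p$ and $\Delta b$ are $\prec g\mathbf 1_{\{\mu\leq\kappa\}}$, and $v,Dv\prec\mathbf 1_1+gh$. So \eqref{H2} and Lemma \ref{prod}(b) give
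\[
\big\|(|\nabla p|+|\Delta b|)(|v|+|Dv|)\big\|_{L^2}\lesssim\sum_{\mu\leq\kappa}\mu^{1/2}\epsilon c_1+\epsilon^2c_1\lesssim\epsilon c_1.
\]
This bounds $|\nabla p|v$. By \eqref{dp} it also bounds the commutator terms of $e_k$ in $L^1$, up to a term $\prec gG^2h^2$. Terms $\prec\QQ h$ are acceptable by Lemma \ref{prod}(d), and we discard them from now on.

\subsection{Reduction to quadrilinear forms}

Regard $p$ in \eqref{cubic} as a frozen parameter. Then $\TT$ is a trilinear multiplier applied to $u-Q$. With $E_i=e^{iy\cdot\xi_i}$ and $\eta_i=\eta(\xi_i/\kappa)$, its symbol is
\begin{align*}
\tau=\int K(y)\big[&-|\xi_2|^2\eta_2(E_1-\eta_1)(E_3-\eta_3)+(\xi_1\cdot\xi_3)E_1(\overline{E_2}-\eta_2)E_3\\
&+(\xi_1\cdot\xi_2)(2E_1-\eta_1)\eta_2(E_3-\eta_3)\big]\,dy.
\end{align*}
Let $\xi_0=\xi_1-\xi_2+\xi_3$. Each monomial is a real polynomial, times some of the $\eta_i$, times $\varphi$ evaluated at the signed sum of the remaining frequencies. Hence
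\begin{equation}\label{supp}
\tau\text{ is smooth, real, and supported in }\{4/5\leq|\xi_0|\leq5/4\}.
\end{equation}

We decompose the three inputs into frequencies $\mu=(\mu_1,\mu_2,\mu_3)$. In \eqref{cubic}, a factor $z$ is a superposition of translates of $u_{\mu_i}$ of total mass $\lesssim\langle y\rangle g(\mu_i)$. Each other factor has mass $\lesssim\mu_i$. Every term contains a factor $z$, so the total mass is bounded by
\[
w_\mu=\min(\mu_{\min},1)\,\mu_{\rm med}\,\mu_{\max}.
\]
By \eqref{supp} we have $\mu_{\max}\gtrsim1$, so $\TT\prec gGH$. Also by \eqref{supp}, differentiation with $p$ frozen acts as convolution with a fixed Schwartz function. A derivative which falls on $p$ gives a term $\prec g^2GH$.

For a symbol $\qq(\xi_1,\ldots,\xi_4)$ let $U=\mathcal F(u-Q)$ and
\[
\Lambda[\qq](x)=(2\pi)^{-4d}\int e^{ix\cdot(\xi_0-\xi_4)}\,\qq\ \mathsf S_{p(x)}\big(U(\xi_1),\ldots,U(\xi_4)\big)\,d\xi_1\cdots d\xi_4.
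\]
By Proposition \ref{eqn} and \eqref{vu}, what remains of $e_0$ and $e_k$ is $\Im\Lambda[\qq]$, with
\[
\qq=2\tau\varphi(\xi_4)\quad\text{and}\quad\qq=(\xi_0+\xi_4)_k\,\tau\varphi(\xi_4)
\]
respectively. Both symbols are real. We write $\Lambda[\qq]=\sum_\mu\Lambda_\mu$ and set $\mu_4=1$. The discussion above shows that
\begin{equation}\label{rep}
\Lambda_\mu=\int\mathsf S_p(u_{\mu_1}^{y_1},\ldots,u_{\mu_4}^{y_4})\,dm_\mu(y),\qquad\int\prod_{i=1}^4\langle g(\mu_i)y_i\rangle\,d|m_\mu|\lesssim w_\mu.
\end{equation}
We call $\mu$ {\it balanced} if $\mu_1,\mu_2,\mu_3\in[1/10,10]$.

\subsection{Unbalanced frequencies}

Let $\nu_1\leq\ldots\leq\nu_4$ be the increasing rearrangement of $\mu_1,\ldots,\mu_4$. By \eqref{supp}, $\nu_3\approx\nu_4\gtrsim1$. We claim that, up to errors whose sum over $\mu$ is $\prec\QQ h$,
\begin{equation}\label{quad}
\|\Lambda_\mu\|_{L^1}\lesssim w_\mu(\nu_1\nu_2)^{-1/2}\nu_4^{-d-1}\prod_{i=1}^4c_{\nu_i}.
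\end{equation}
If $\nu_2\leq\nu_3/10$, apply \eqref{H2} to the pairs $(\nu_1,\nu_3)$ and $(\nu_2,\nu_4)$.

Otherwise $\nu_2\approx\nu_4$. By a smooth partition of unity, split each $u_{\mu_i}$ into $O(1)$ pieces $u_B=\chi_B(D)u_{\mu_i}$, where $B$ is a ball of radius $10^{-4}\mu_i$. Let $\zeta_B=\chi_B(D)\zeta_{\mu_i}$. Call two balls {\it adjacent} if their distance is at most $10^{-4}$ times the larger of their two frequencies.

Four balls which give a nonzero contribution can be split into two nonadjacent pairs. If not, each pairing contains an adjacent pair, so one ball is adjacent to two others. Then three of $\xi_1,\ldots,\xi_4$ agree up to a relative error $1/100$, while $|\xi_0|,|\xi_4|\in[4/5,5/4]$. There are three cases:
\begin{itemize}
\item If these are $\xi_1,\xi_2,\xi_3$, they are all close to $\xi_0$.
\item If they are $\xi_2$, $\xi_4$, and one of $\xi_1,\xi_3$, the remaining one is close to $\xi_0$.
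\item If they are $\xi_1,\xi_3,\xi_4$, then $\xi_2$ is close to $2\xi_4-\xi_0$, whose length is in $[1/3,4]$.
\end{itemize}
In each case $|\xi_i|\in[1/4,5]$ for all $i$. So $\mu$ is balanced, a contradiction.

In \eqref{rep} we replace $u_B$ by $\zeta_B$ in each factor whose frequency exceeds $\nu_2/10$. By \eqref{replace}, the sum of the errors is $\prec g^2GHh$. Consider a nonadjacent pair, with frequencies $\nu\leq\nu'$. If $\nu\leq\nu'/10$ we use \eqref{H2}, which applies because $u_B,\zeta_B\prec\mathbf 1_\nu$. Otherwise both factors have been replaced. The product $\zeta_B\otimes\overline\zeta{}_{B'}^y$ has Fourier support in $|\xi|\approx\nu'$, and we use \eqref{H3}. In both cases the pair has $L^2$ norm $\lesssim\nu^{-1/2}(\nu')^{-(d+1)/2}c_\nu c_{\nu'}$. The Cauchy--Schwarz inequality gives \eqref{quad}.

The terms \eqref{quad} with $\mu_{\max}\approx1$ add up to at most
\[
C\sum_{\nu,\nu'\lesssim1}(\nu\nu')^{1/2}\epsilon^2c_1^2\lesssim\epsilon^2c_1^2.
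\]
Those with $\mu_{\max}\approx\mu_{\rm med}\gg1$ add up to at most
\[
C\sum_\nu\sum_{\nu'\geq1}g(\nu)\nu^{-1/2}(\nu')^{1-d}\epsilon^2c_{\nu'}c_1\lesssim\epsilon^2c_1^2.
\]

\subsection{Balanced frequencies}

We first show that
\begin{equation}\label{mult}
\|W\mathsf S_p\,\phi\|_{\dot H^{1/2}}\lesssim\|\phi\|_{\dot H^{1/2}}\quad\text{for }W\in\mathcal W,
\end{equation}
for each entry of $\mathsf S_p$ and each fixed time. Let $s=4d/3$. We have $|W^y-W|\lesssim\min(1,|y|/|x-x_0|)$ for some $x_0$, and $\|u_\nu\|_{L^s_x}\lesssim\nu^{-3/4}$. So $V=W\mathsf S_p$ is bounded and satisfies $\|V^y-V\|_{L^s}\lesssim|y|^{3/4}$. By H\"older's and Bernstein's inequalities,
\[
\|P_\lambda(VP_\nu\phi)\|_{L^2}\lesssim\min(1,(\nu/\lambda)^{3/4})\|P_\nu\phi\|_{L^2},
\]
and \eqref{mult} follows from Schur's test.

The sum of the balanced terms is $\Lambda[\qq_0]$, where $\qq_0$ is smooth, real, and supported where all $|\xi_i|\in[1/12,12]$. By \eqref{sym}, $2i\Im\Lambda[\qq_0]=\Lambda[\qq_0-\qq_0^*]$, where $\qq_0^*=\qq_0(\xi_2,\xi_1,\xi_4,\xi_3)$. The difference vanishes when $\xi_1=\xi_2=\xi_3=\xi_4$. By Taylor's formula,
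\[
\qq_0-\qq_0^*=(\xi_1-\xi_2)\cdot\qq_1+(\xi_3-\xi_4)\cdot\qq_2+(\xi_1-\xi_4)\cdot\qq_3.
\]
After multiplication by a cutoff, the $\qq_j$ are smooth and supported where all $|\xi_i|\in[1/15,15]$.

We write each $\qq_j$ as the Fourier transform of a Schwartz function, and use \eqref{replace} to replace $u_{\mu_i}$ and $\nabla u_{\mu_i}$ by $\zeta_{\mu_i}$ and $\nabla\zeta_{\mu_i}$. Up to an error $\prec\QQ h$, the function $\Im\Lambda[\qq_0]$ becomes a superposition, of finite total mass, of terms
\[
\mathsf S_p\,\partial_k(\phi_1\overline{\phi_2})\,\phi_3\overline{\phi_4}.
\]
Here the $\phi_i$ are translates of components of functions $\zeta_\nu$ with $\nu\in[1/20,20]$. By \eqref{mult} and \eqref{H3}, the $\NN$ norm of such a term is at most
\[
C\|\phi_1\overline{\phi_2}\|_{L^2_t\dot H^{1/2}}\|\phi_3\overline{\phi_4}\|_{L^2_t\dot H^{1/2}}\lesssim c_1^4\leq\epsilon^2c_1^2.
\]
This completes the proof of Lemma \ref{source}.

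\section{Proof of Theorem \ref{Main2}}\label{s6}

The notation in this section is independent of the previous ones. We give $\mathbb S^2$ a metric $\varrho(|z|)|dz|^2$, where $z$ is the stereographic coordinate, and let $Q$ be the point $z=0$. The equation becomes
\begin{equation}\label{zeq}
i\partial_tz+\Delta z+\Gamma(z)\nabla z\cdot\nabla z=0,\qquad\Gamma=\partial_z\log\varrho.
\end{equation}
It is invariant under $z(t)\mapsto\overline z(T-t)$, so we may construct solutions which blow up as $t$ decreases to $0$.

A {\it regular self-similar solution} is a smooth solution of \eqref{zeq} for $t>0$ of the form $z^*=t^{i\omega}Y(|x|^2/t)$, where $\omega\in\R$, $Y$ is not constant, and $Y(s)=s^{i\omega}\mathcal Y(1/s)$ with $\mathcal Y$ smooth up to $0$. Such a solution is smooth up to $t=0$ for $x\neq0$, and $|\nabla^kz^*|\lesssim(|x|+t^{1/2})^{-k}$ for all $k\geq0$.

\subsection{Truncation}

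We solve backwards from the singularity, in the manner of \cite{Me}.

\begin{lemma}\label{trunc}
If a regular self-similar solution exists, then the conclusion of Theorem \ref{Main2} holds.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ for $|x|\leq2$ and to $0$ for $|x|\geq3$. On $\{x\neq0\}$ the equation determines a formal power series in $t$ with initial value $\chi z^*(\cdot,0)$. Its coefficients agree with those of $\chi z^*$ outside $2\leq|x|\leq3$. By Borel's lemma, we can add to $\chi z^*$ a smooth function supported in this annulus, so that the sum $z^a$ solves \eqref{zeq} up to an error $E$ which is $O(t^M)$ in $H^k$ for all $M$ and $k$.

Let $t_j\downarrow0$. Let $z=z_j$ be the solution with $z(t_j)=z^a(t_j)$ given by Proposition \ref{local}, and let $w=z-z^a$. Define
\[
\mathcal E_k=\sum_{|\alpha|\leq k}t^{|\alpha|-d/2}\int\varrho(|z|)|\partial^\alpha w|^2\,dx.
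\]
Suppose that $\sum_{|\alpha|\leq\sigma_0}t^{|\alpha|-d/2}\|\partial^\alpha w\|_{L^2}^2\leq1$. We claim that for $k\geq\sigma_0$ and all $M$,
\begin{equation}\label{gron}
\mathcal E_k'\leq C_kt^{-1}\mathcal E_k+C_{k,M}t^M.
\end{equation}
Rescale so that $t=1$. Then all derivatives of $z^a$ are bounded, and so is $\|w\|_{W^{2,\infty}}$. By the Moser inequalities, for $|\alpha|\leq k$,
\[
\|(i\partial_t+\Delta+2\Gamma(z)\nabla z\cdot\nabla)\partial^\alpha w\|_{L^2}\lesssim\|w\|_{H^k}+\|E\|_{H^k}.
\]
Moreover,
\[
\varrho\,(\Delta+2\Gamma\nabla z\cdot\nabla)=\nabla\cdot\varrho\nabla+2i\varrho\,\Im(\Gamma\nabla z)\cdot\nabla,
\]
which is symmetric up to a bounded multiplication operator. This proves \eqref{gron}.

Taking $M>C_k$ in \eqref{gron} gives $\mathcal E_k(t)\lesssim t^{M+1}$, uniformly in $j$. By continuity, the assumption on $w$ persists on $[t_j,T]$ for some $T>0$ independent of $j$. By compactness we obtain a solution $z\in C((0,T]:H^\infty)$ such that $z-z^a=O(t^M)$ in $H^k$ for all $M$ and $k$.

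Hence $\|\nabla z(t)\|_{L^\infty}\approx t^{-1/2}$ as $t\to0$. The map with coordinate $z^a$ has derivatives of order $k$ bounded by $C_k|x|^{-k}$. Splitting it at $|x|\approx1/\lambda$ shows that it is bounded in $\BB$. The same is then true of the solution.
\end{proof}

\subsection{Spheres of revolution}

Assume $d\geq3$. In the coordinate $\zeta=\log z$, with $\ell=\Re\zeta$, the metric has the form $G(\ell)|d\zeta|^2$. We look for a solution $i\log t+\zeta(s)$, with $s=|x|^2/(4t)$. In terms of $\Theta=G\zeta'=\nu+ij$, the equation is
\[
s\Theta'+(d/2-is)\Theta-G-\frac{s}{2G^2}\frac{dG}{d\ell}|\Theta|^2=0.
\]
Take its imaginary part, and the real part of its product with $\overline\Theta$. If $\nu>0$ and $e=|\Theta|^2/G$, the equation is equivalent to
\[
sj'+\tfrac d2j=s\nu,\qquad se'+d\,e=2\nu.
\]

Choose $\nu>0$ smooth on $[0,\infty)$, with $\nu=s^{-2}$ for $s\geq1$ and $\int_0^1s^{d/2}\nu\,ds=2/(d-2)$. Define
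\[
j=s^{-d/2}\int_0^s\sigma^{d/2}\nu\,d\sigma,\quad e=2s^{-d}\int_0^s\sigma^{d-1}\nu\,d\sigma,\quad G=\frac{\nu^2+j^2}e,\quad\zeta'=\frac{\nu+ij}G.
\]
These functions are smooth on $[0,\infty)$. For $s\geq1$,
\[
j=\frac2{(d-2)s},\qquad e=\frac2{(d-2)s^2}+Cs^{-d}.
\]
So $G$ is a smooth positive function of $1/s$ near $s=\infty$, with limit $2/(d-2)$. Also $\zeta-i\log s$ is a smooth function of $1/s$.

Since $\ell'=\nu/G>0$, the function $\ell$ is a diffeomorphism of $[0,\infty]$, with coordinate $1/s$ at infinity, onto a compact interval. Thus $G$ is a smooth positive function of $\ell$ on this interval. We extend it so that the metric is round near the poles. Then $t^ie^{\zeta(s)}$ is a regular self-similar solution, and case (b) follows.

\subsection{The round sphere}

Here $\Gamma=-2\overline z/(1+|z|^2)$. Let $\hbar=4/d=\delta^3$ and $\beta=\delta^2b/2$, where $b\in[1,3]$ is a parameter. We look for
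\[
z^*=t^{-i/(2\hbar\beta)}\,Y(s),\qquad s=\frac{\hbar|x|^2}{8\beta t}.
\]
With $\gamma=1/s-i\beta$, the equation becomes
\begin{equation}\label{Y}
\hbar^2Y''+2\hbar\gamma Y'+\frac Ys=\frac{2\hbar^2\overline Y(Y')^2}{1+|Y|^2}.
\end{equation}
Let $P=\hbar Y'/Y$, $W=|Y|^2$, and $P^*(s)=\overline{P(\overline s)}$. Then
\begin{equation}\label{P}
\hbar P'+P^2+2\gamma P+\frac1s=\frac{2W}{1+W}P^2,\qquad\hbar W'=(P+P^*)W.
\end{equation}
An important quantity is
\[
k^2=\frac1s-\gamma^2=\frac{s-1}{s^2}+\frac{2i\beta}s+\beta^2.
\]
For $s=1+\delta^2y$ and $y$ bounded, $k^2=\delta^2(y+ib)+O(\delta^4)$. Near $s=1$ we are thus led to the equation
\begin{equation}\label{airy}
\Xi''+(y+ib)\Xi=0.
\end{equation}
Let $\mathcal A(w)=\mathrm{Ai}(e^{i\pi/3}w)$. Up to a constant, $\mathcal A(y+ib)$ is the only solution of \eqref{airy} which decays in the direction $e^{-i\pi/4}$. The zeros of $\mathcal A$ are simple and lie on the ray $\arg w=2\pi/3$. The first is $w_0=2.33\ldots e^{2\pi i/3}$, so $\Re w_0<-1$ and $\Im w_0\in(2,5/2)$.

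We match a solution which is regular at infinity with one which is regular at the origin. The matching point is $s_0=1+\delta^2X$.

\begin{lemma}\label{outer}
There is $X\geq1$ such that the following holds for $d$ large, $b\in[1,3]$, and $0<W_0\leq e^{-1/\delta}$. The system \eqref{P} has a solution $(P_{\rm out},W)$ on $[s_0,\infty)$ with $W(s_0)=W_0$, and $s^2(P_{\rm out}-1/(2i\beta s))$ is a smooth function of $1/s$ up to $0$. The value $P_{\rm out}(s_0)$ is continuous in $(b,W_0)$, and uniformly in these parameters
\[
\delta^{-1}(P_{\rm out}+\gamma)(s_0)\to(\mathcal A'/\mathcal A)(X+ib)\quad\text{as }d\to\infty.
\]
\end{lemma}

\begin{proof}
We work in the sector $\Sigma=\{|\arg(s-s_0)|\leq\pi/4\}$. There $|\arg((s-1)/s^2)|\leq\pi/4$ and $|\beta s/(s-1)|\lesssim X^{-1}+\delta^2$. So, for $X$ and $d$ large, the principal square root satisfies
\[
|\arg k|\leq\pi/6,\qquad|k|^2\approx|s-1||s|^{-2}+\delta^4,\qquad|k-\beta|\lesssim(\beta|s|)^{-1}.
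\]
Let $P_0=-\gamma-ik$ and $\vartheta=\hbar/(|s-1|+\delta^4|s|^2)\approx\hbar|ks|^{-2}$. We have $P_0^2+2\gamma P_0+1/s=0$, hence $P_0'=i(2P_0+1)/(2ks^2)$. Therefore
\begin{equation}\label{P0}
\hbar|P_0'|\lesssim|k|\vartheta,\qquad\vartheta\lesssim X^{-3/2}|k|,\qquad|P_0|+\vartheta\lesssim(\beta|s|)^{-1}.
\end{equation}
Writing $P=P_0+\psi$, we must solve
\begin{gather*}
\hbar\psi'-2ik\psi=F:=-\hbar P_0'-\psi^2+\frac{2W}{1+W}P^2,\\
W=W_0\exp\Big(\hbar^{-1}\int_{s_0}^s(P+P^*)\Big).
\end{gather*}
We look for a fixed point of
\[
\psi(s)\mapsto-\hbar^{-1}\int_s^{s+e^{-i\pi/4}\infty}\exp\Big(-\frac{2i}\hbar\int_s^{s'}k\Big)F(s')\,ds'
\]
among continuous functions on $\Sigma$, holomorphic inside, with $|\psi|\leq M\vartheta$. The ray of integration stays in $\Sigma$, and $\vartheta$ decreases along it. The exponential is at most $\exp(-c\hbar^{-1}\int|k||ds'|)$. So if $|F|\leq|k|\vartheta$, the integral is bounded by $C\vartheta$.

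To bound $W$, note that
\[
P_0+P_0^*=-\frac2s\Big(1-\frac{2\beta}{k+k^*}\Big).
\]
Consider a ray in $\Sigma$ starting at $s_0$, and let $\theta$ be a small constant. Where $|s|\leq\theta\beta^{-2}$, the ratio $\beta/|k|$ is small, so $\Re[(P_0+P_0^*)ds]\leq-|ds|/|s|$. On the rest of the ray $|P_0+P_0^*|\lesssim(\beta|s|)^{-2}$, and this has a bounded integral. Hence $\Re\int_{s_0}^s(P_0+P_0^*)\leq0$ for $d$ large. In addition, $\hbar^{-1}\int\vartheta|ds|\lesssim\log(1/\delta)$. It follows that both $W$ and its Lipschitz constant with respect to $\sup|\psi|/\vartheta$ are $O(\delta^{-CM}e^{-1/\delta})$.

Since $|k|\vartheta\gtrsim\hbar|s|^{-2}$, the last term of $F$ is negligible by \eqref{P0}. Again by \eqref{P0}, the map is a contraction if we choose first $M$, then $X$, and then $d$ large. Continuity in $(b,W_0)$ follows from uniqueness and normal families.

For fixed $d$, write the first equation in \eqref{P} as
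\[
2i\beta P=\frac{1+2P}s+\hbar P'+\frac{1-W}{1+W}P^2.
\]
Since $P=O(1/s)$, Cauchy's estimates give $P=1/(2i\beta s)+O(s^{-2})$ in smaller sectors. Thus $P+P^*=O(s^{-2})$. If $P$ has an expansion in powers of $1/s$ with error $O(s^{-j})$, $j\geq2$, then $W$ has one with error $O(s^{1-j})$. The equation then gives one for $P$ with error $O(s^{-j-1})$. So $P$ has a complete expansion, which may be differentiated. This is the asserted smoothness.

Finally let $\Psi(y)=\delta^{-1}(P+\gamma)(1+\delta^2y)$ on $|\arg(y-X)|\leq\pi/4$. Then $|\Psi+ik/\delta|\leq M/|y|$. On compact sets, \eqref{P} gives $\Psi'+\Psi^2+y+ib=O(\delta)$. Any subsequential limit therefore satisfies $\Psi=-i(y+ib)^{1/2}+O(1/|y|)$, and $\exp\int\Psi$ solves \eqref{airy}. This solution decays in the direction $e^{-i\pi/4}$, so it is a multiple of $\mathcal A(y+ib)$.
\end{proof}

We turn to the origin. Equation \eqref{Y} has the form $sY''+\frac d2Y'=-\hbar^{-2}Y+sF(Y,Y')$, with $F$ smooth. The contraction principle gives a unique $C^1$ solution near $s=0$ with $Y(0)=A\geq1$, depending continuously on $(A,b)$. By elliptic regularity it is a smooth function of $x$. The function $R=-P=R_1+iR_2$ satisfies $R(0)=1/2$ and
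\[
\hbar R'=\frac{1-2R}s+2i\beta R+nR^2,\qquad n=\frac{1-|Y|^2}{1+|Y|^2}.
\]
As long as $s\leq1$ and $|Y|\geq1$, we have $-1\leq n\leq0$, and $R$ stays in the rectangle
\begin{equation}\label{rect}
1/4\leq R_1\leq2/3,\qquad|R_2|\leq\beta.
\end{equation}
Indeed, $\hbar R_1'\geq7/16-2\beta^2$ on the left side and $\hbar R_1'\leq-1/3+3\beta^2$ on the right side. On the sides $R_2=\pm\beta$ we have $\pm\hbar R_2'\leq-2\beta/3$.

Thus $\hbar(\log|Y|)'=-R_1\leq-1/4$. Let $s_*=1+\delta^2y_*$ be the first point of $[0,1]$ where $|Y|=1$, with $s_*=1$ if there is none. It is continuous in $(A,b)$. It equals $0$ for $A=1$, and it equals $1$ for $A=e^{1/\hbar}$. Let $w=y_*+ib$.

Let $\Xi_w$ be the solution of \eqref{airy} with $\Xi_w(y_*)=0$ and $\Xi_w'(y_*)=1$. For $w=w_0$ it is a multiple of $\mathcal A(y+ib)$, so it does not vanish at $X$. We fix $r\in(0,1/2)$ such that, on the disc $\mathcal D=\{|w-w_0|\leq r\}$, we have $\Xi_w(X)\neq0$ and $w_0$ is the only zero of $\mathcal A$.

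\begin{lemma}\label{inner}
If $d$ is large and $w\in\mathcal D$, then $Y$ extends to $[0,s_0]$ and $0<|Y(s_0)|^2\leq e^{-1/\delta}$. Uniformly in $(A,b)$ with $w\in\mathcal D$,
\[
\delta^{-1}(P+\gamma)(s_0)-(\Xi_w'/\Xi_w)(X)\to0\quad\text{as }d\to\infty.
\]
\end{lemma}

\begin{proof}
Let $\tau=(s-s_*)/\hbar\in[0,(X-y_*)/\delta]$, so that $y=y_*+\delta\tau$. Write $Y=Y(s_*)EV$, where $E=\exp(-\int_0^\tau\gamma\,d\tau')$. Then $|E|^2\leq e^{-\tau}$, and with dots denoting derivatives in $\tau$,
\begin{equation}\label{V}
\ddot V+(k^2-\dot\gamma)V=\frac{2|E|^2\,\overline V(\dot V-\gamma V)^2}{1+|EV|^2}.
\end{equation}
Here $V(0)=1$, $\dot V(0)=(\gamma-R)(s_*)$, and $k^2-\dot\gamma=\delta^2(y+ib)+O(\delta^3)$.

It suffices to argue along a sequence $d\to\infty$ on which $w$ and $\dot V(0)$ converge. By \eqref{rect}, the limit of $\dot V(0)$ lies in $[1/3,3/4]$. On bounded intervals $V$ converges in $C^1$ to the real solution of
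\[
\ddot V_\infty=\frac{2e^{-2\tau}V_\infty(\dot V_\infty-V_\infty)^2}{1+e^{-2\tau}V_\infty^2},
\]
which is increasing and convex. The function $R_\infty=1-\dot V_\infty/V_\infty$ satisfies $R_\infty\leq1$ and $\dot R_\infty\geq1-2R_\infty-R_\infty^2$. So $R_\infty\geq1/4$ for all $\tau$. Hence $e^{-\tau}V_\infty\leq e^{-\tau/4}$ and $0\leq\ddot V_\infty\leq2e^{-\tau/2}V_\infty$. Therefore $V_\infty$ is global, and $\dot V_\infty$ increases to a limit $a\in(0,\infty)$.

Let $m(\tau)=1+\sup_{[0,\tau]}|\dot V|$, so that $|V|\leq(1+\tau)m$. By \eqref{V},
\[
|\ddot V|\leq C\delta^2(1+\tau)m+Ce^{-\tau}(1+\tau)^3m^3.
\]
For any fixed $L$ we have $m(L)\leq a+2$ once $d$ is large. Taking $L$ large, Gronwall's inequality and continuity show that $m$ is bounded on the whole interval, uniformly in $d$ and $L$.

The integral over $\tau\geq L$ of the right-hand side of \eqref{V} is then $O(e^{-L/2})$. Let $d\to\infty$ and then $L\to\infty$. We find that $\delta V$, as a function of $y$, converges in $C^1$ near $y=X$ to $a\Xi_w$. This proves the lemma, because $P+\gamma=\dot V/V$ and $|Y(s_0)|^2\lesssim\delta^{-2}e^{-(X-y_*)/\delta}$.
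\end{proof}

We can now match the two solutions. Let $\mathcal K$ be the compact set of points $(A,b)$ in the rectangle
\[
\mathcal R=[1,e^{1/\hbar}]\times[\Im w_0-r,\Im w_0+r]
\]
for which $w\in\mathcal D$. On $\mathcal K$ apply Lemma \ref{outer} with $W_0=|Y(s_0)|^2$. The two lemmas and the constancy of the Wronskian give
\[
\delta^{-1}(P-P_{\rm out})(s_0)=\frac{\mathcal A(w)}{\Xi_w(X)\mathcal A(X+ib)}+o(1)=\phi(w)\,(w-w_0+\mathcal E).
\]
Here $\phi$ is continuous and nonvanishing on $\mathcal D$, and independent of $d$. The function $\mathcal E$ is continuous on $\mathcal K$, and $|\mathcal E|\leq r/2$ for $d$ large. Extend $\mathcal E$ continuously to $\mathcal R$ with the same bound.

The real part of $w-w_0+\mathcal E$ is negative for $A=1$ and positive for $A=e^{1/\hbar}$. Its imaginary part has opposite signs on the other two sides of $\mathcal R$. By the Poincar\'e--Miranda theorem it has a zero. There $|w-w_0|\leq r/2$, so this zero lies in $\mathcal K$, and $P(s_0)=P_{\rm out}(s_0)$.

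For these parameters, $Y(s_0)\exp(\hbar^{-1}\int_{s_0}^sP_{\rm out})$ continues $Y$ as a solution of \eqref{Y} on $[s_0,\infty)$. By Lemma \ref{outer}, it equals $s^{-i/(2\hbar\beta)}$ times a smooth function of $1/s$. Thus $z^*$ is a regular self-similar solution for every sufficiently large $d$. Case (a) of Theorem \ref{Main2} now follows from Lemma \ref{trunc}.

\end{document}
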